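\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\mm}{\mathbf m}
\newcommand{\ee}{\mathbf e}
\newcommand{\rr}{\mathsf r}
\newcommand{\vv}{\mathsf v}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\title{$D$-simple cones are self-dual and unirational}
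\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study normal complex singularities that are simple as modules over their rings of differential operators. We show that every such singularity is analytically a cone with a Fourier transform: for a suitable grading, its algebra of symbols has a conjugate-linear automorphism exchanging functions of degree $m$ with symbols of order $m$ and degree $-m$. It follows that the cone is dominated by an affine space. In particular, a projective manifold with a $D$-simple section ring is unirational. We also show that in each dimension only finitely many normal singularities have differential signature above a given positive number.
\end{abstract}

\section{Introduction}

A $\C$-algebra $R$ is \emph{$D$-simple} if it is a simple module over its ring $D_R$ of $\C$-linear differential operators. Smooth domains and their direct summands are $D$-simple \cite[Proposition~3.1]{Smith}. On the other hand, Mallory \cite{Mallory} showed that the cone over a smooth cubic surface is not, although it is a Gorenstein rational singularity. He used Hsiao's theorem \cite{Hsiao} that a projective manifold with a $D$-simple section ring has big tangent bundle. Two questions remain:
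\begin{enumerate}
\item Which rings are $D$-simple (\cite[Question~0.13.3]{LS}), and what do they have that a general klt singularity lacks?
\item What does $D$-simplicity of a section ring force on the underlying projective variety?
\end{enumerate}
On the second question, \cite{Mallory} shows that the variety is uniruled, and Fano if the ring is $\mathbb Q$-Gorenstein and generated in degree one.

A polynomial ring is $D$-simple because $D_R$ contains a second copy of $R$, the operators with constant coefficients, and the Fourier transform exchanges the two copies. We show that, on the level of symbols, every normal $D$-simple cone has this symmetry.

For a normal domain $R$ of finite type over $\C$, let
$$A(R)=\bigoplus_{m\ge0}A_m,\qquad A_m=\Hom_R(\Sym^m\Omega_R,R).$$
This is a Poisson algebra, and $A_m$ receives the symbols of the operators of order $m$. If $R$ is graded, we write $A_{m,e}$ for the part of $A_m$ of degree $e$. A grading is \emph{positive} if $R=\bigoplus_{e\geq0}R_e$ and $R_0=\C$.

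\begin{thm}\label{main}
Let $R$ be a normal, positively graded domain of finite type over $\C$, of dimension $d$. If $R$ is $D$-simple, then it has a second positive grading, commuting with the first, with the following properties.
\begin{enumerate}
\item There is a conjugate-linear automorphism $\cF$ of the Poisson algebra $A(R)$ with $\cF(A_{m,e})=A_{m+e,-e}$. In particular $A_{m,e}=0$ for $e<-m$, and $\cF$ maps $\bigoplus_m A_{m,-m}$ isomorphically onto $R$.
\item For every smooth point $x\in\Spec R$ there is a degree-preserving embedding $R\hookrightarrow\C[z_1,\dots,z_d]$, with $\deg z_i=1$, such that $\A^d\to\Spec R$ is \'etale at some point over $x$.
\end{enumerate}
In particular, $\Spec R$ and $\Proj R$ are unirational.
\end{thm}

One need not assume a grading.

\begin{thm}\label{local}
Let $x$ be a closed point of a normal complex variety $X$. If $\cO_{X,x}$ is $D$-simple, then $\widehat\cO_{X,x}$ is the completion of a normal, positively graded domain with properties (1) and (2).
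\end{thm}

These statements apply to every direct summand of a smooth $\C$-domain. Such rings were known to be of klt type \cite{Zhuang}. Their singularities turn out to be cones over unirational varieties, whatever the birational type of the smooth overring.

Brenner, Jeffries and N\'u\~nez-Betancourt \cite{BJNB} measure $D$-simplicity by the \emph{differential signature}. The symmetry in (1) leads to a finiteness theorem for this invariant.

\begin{thm}\label{finite}
Fix $d$ and $\varepsilon>0$. Up to analytic isomorphism, there are only finitely many normal complex algebraic singularities of dimension $d$ with differential signature at least $\varepsilon$.
\end{thm}

\begin{rem}
Fourier transforms on singular varieties were known in cases with a large symmetry group, such as quadric cones \cite{KM} and base affine spaces \cite{GK}. Obstructions to $D$-simplicity have been found by studying the tangent bundles of particular varieties \cite{Mallory,HLS}. Fu and Liu \cite{FL} obtained symplectic singularities from algebras of symmetric tensors when the projectivized tangent bundle is of Fano type.

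Our proof shows that $D$-simplicity makes $\Spec A(R)$ symplectic. It then relies on the recent preprints of Xu--Zhuang \cite{XZ} and Odaka \cite{Odaka}, which build on \cite{NO} and give every symplectic singularity a hyperk\"ahler cone metric. What we need from them is stated as Theorem~\ref{hk}. We do not prove a converse to Theorem~\ref{main}.
\end{rem}

Section~\ref{symbols} fixes notation, and Section~\ref{positivity} collects two facts on linear systems. In Section~\ref{lower} we bound the poles of the Poisson bracket from below, using reduced norms in characteristic $p$. In Section~\ref{upper} we bound them from above, using Bochner's formula. Section~\ref{symplectic} compares the bounds and shows that $\Spec A(R)$ is symplectic. Theorems~\ref{main} and~\ref{local} are proved in Section~\ref{fourier}, and Theorem~\ref{finite} in Section~\ref{signature}. Section~\ref{sections} returns to tangent bundles.

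\section{Differential operators, symbols and valuations}\label{symbols}

Let $X=\Spec R$ be a normal variety of dimension $d$ with smooth locus $X^\circ$. Put $U=T^*X^\circ$ and $n=2d$. By normality $A:=A(R)=\cO(U)$. If $D^m$ denotes the operators of order at most $m$, then $D^m/D^{m-1}\subset A_m$. We write $\sigma$ for the symplectic form of $U$, $\Omega=\sigma^d$ for its volume form, and $\pi$ for its Poisson bivector. Our sign convention is $\{\theta,f\}=\theta(f)$ for $\theta\in A_1$ and $f\in R$.

\begin{exa}
Let $R=\C[x_0,\dots,x_d]/(x\cdot x)$, with $\deg x_i=2$. A covector at $x$ is a vector $\zeta$ taken modulo $x$. The symbols
$$g_i=(\zeta\cdot\zeta)x_i-2(x\cdot\zeta)\zeta_i$$
lie in $A_{2,-2}$ and satisfy $\sum g_i^2=0$. For fixed $x$, the map $\zeta\mapsto(g_i)$ is the stereographic parametrization of the quadric. The parametrizations in Theorem~\ref{main} are built in the same way.
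\end{exa}

\begin{rem}\label{lambda}
Let $B=\bigoplus_{m\ge0}B_m$ be a Poisson algebra with bracket of degree $-1$, where $B_0$ is a normal domain of finite type. There is a homomorphism of graded Poisson algebras $\Lambda\colon B\to A(B_0)$, given on $g\in B_m$ by
$$\Lambda(g)(df)=\tfrac1{m!}\{\cdots\{g,f\},\dots,f\}\qquad(f\in B_0).$$
It is multiplicative by the Leibniz rule. It preserves brackets by the Jacobi identity and induction on degrees, since only the elements of $B_0$ commute with $B_0$ in $A(B_0)$. For $B=A(R)$ it is the identity.
\end{rem}

All our results are clear for smooth $X$, so we assume that $X$ is singular. Let $\fa=(f_1,\dots,f_l)\subset R$ be the ideal of the singular locus. A \emph{model} is a finitely generated graded subalgebra $B\subset A$ containing $A_0$ and $A_1$. For every model, $U=\Spec B\smallsetminus V(\fa)$.

Let $w=\ord_S$ be a divisorial valuation of $\C(U)$. Choose rational functions $y_1,\dots,y_n$ such that the $d\log y_i$ form a basis of $\Omega^1(\log S)$ at the generic point of $S$. Set
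$$a(w)=w\Bigl(\frac{\Omega}{d\log y_1\wedge\dots\wedge d\log y_n}\Bigr),\qquad
\lambda(w)=-\min_{i,j}\,w\Bigl(\frac{\{y_i,y_j\}}{y_iy_j}\Bigr).$$
Thus $a(w)=1+\ord_S\Omega$ is a log discrepancy, and $\lambda(w)$ is the order of the pole of $\pi$ as a logarithmic bivector. We extend both homogeneously to positive rational multiples of $\ord_S$, which we also call divisorial. For all rational functions $g,g'$,
\begin{equation}\label{bracket}
w(\{g,g'\})\ge w(g)+w(g')-\lambda(w).
\end{equation}
Let $\Sigma$ be the set of divisorial valuations $w$ with $w\ge0$ on $A$ and $w(\fa)>0$.

A \emph{compactification} is a smooth projective variety $W\supset U$ whose boundary $W\smallsetminus U$ is a simple normal crossing divisor supporting an ample divisor. We obtain these from a projective closure of $\Spec B$ by blowing up outside $U$. In this way we can make a given $w\in\Sigma$ correspond to a boundary component, and resolve any rational map that is regular on $U$.

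\section{Positivity of boundary divisors}\label{positivity}

We do not yet know that $A$ is finitely generated, so we must approximate it. Let $W\supset U$ be smooth and projective over an affine variety, and let $L$ be an effective divisor with support $W\smallsetminus U$. For a divisorial valuation $w$ with a center on $W$, put
$$\rho_m(w)=\tfrac1m\max\{-w(g): 0\ne g\in H^0(W,mL)\}\in[0,w(L)].$$

\begin{lem}\label{uniform}
There is a constant $C$ such that $\rho_j(w)\le\rho_m(w)+Cw(L)/m$ for all $j,m,w$.
\end{lem}

\begin{proof}
Let $\fb_m$ be the base ideal of $mL$, so that $w(\fb_m)=m(w(L)-\rho_m(w))$. Let $J_m$ be the asymptotic multiplier ideal of $mL$. Subadditivity gives $\fb_j^m\subset J_{jm}\subset J_m^j$, and hence $w(J_m)\le m(w(L)-\rho_j(w))$.

There is a divisor $G$ such that $\cO(G+mL)\otimes J_m$ is globally generated for all $m$. This is \cite[Corollary~11.2.13]{Laz}, whose proof works over an affine base. Since $U$ is quasi-affine, the base ideal of $m_0L-G$ contains $\cO(-m_1L)$ for some $m_0,m_1$. Hence $\fb_m\supset J_{m-m_0}\cdot\cO(-m_1L)$ for $m>m_0$. We can take $C=\max(m_0,m_1)$.
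\end{proof}

Now let $W$ be a compactification, so that $L$ is big. Let $W_m\to W$ be a compactification resolving $\fb_m$, and denote the pullback of $L$ again by $L$. Put $P_m=\sum_S\rho_m(S)S$, where $S$ runs over the boundary components of $W_m$. Then $mP_m$ is the free part of $mL$. By Fujita approximation and the orthogonality estimate \cite[Theorem~4.1]{BDPP} (see also \cite[\S11.4]{Laz}), there is a sequence $m\to\infty$ along which
\begin{equation}\label{ortho}
P_m^n\to\vol(L)>0,\qquad (L-P_m)\cdot P_m^{n-1}\to0.
\end{equation}
All limits in $m$ in the next two sections are taken along this sequence.

\section{A lower bound from characteristic $p$}\label{lower}

The symbol of an operator $\delta$ does not see the equation $\delta(f)=1$. We use instead the reduced norm of $\delta$ modulo $p$, which is also a function on the cotangent bundle. The return to characteristic $0$ rests on a semicontinuity property of volumes; compare \cite{Jiao} for families in characteristic $0$.

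\begin{prop}\label{lowerbound}
Suppose that $\delta(f)=1$, where $f\in\fa$ and $\delta\in D_R$ has order $N$. Then $\lambda(w)\ge w(\fa)/N$ for all $w\in\Sigma$.
\end{prop}

\begin{proof}
Suppose that $w\in\Sigma$ violates the inequality. The restriction $v$ of $w$ to $\C(X)$ is nontrivial, hence divisorial. Rescale so that $v=\ord_F$. Choose a rational $s\ge0$ with $\lambda(w)\le s<v(f)/N$.

\emph{Step 1: a monomial valuation.}
Let $x_1$ be a uniformizer of $v$, and let $x_2,\dots,x_d$ lift a transcendence basis of $\C(F)$. Let $\eta_i$ be the symbol of $\vartheta_i=x_i\partial/\partial x_i$. For rational $t\geq 0$, define a divisorial valuation of $\C(U)=\C(X)(\eta_1,\dots,\eta_d)$ by
$$v_t\Bigl(\sum c_\alpha\eta^\alpha\Bigr)=\min_\alpha\bigl(v(c_\alpha)+t|\alpha|\bigr).$$
We have $\partial g/\partial\eta_i=\{g,x_i\}/x_i$. If $g=\sum c_\alpha\eta^\alpha\in A_j$, applying \eqref{bracket} $j$ times gives $v(c_\alpha)\ge-j\lambda(w)$. Hence $v_s\in\Sigma$. Fix a compactification $W$ with a boundary component $S$ such that $\ord_S$ is proportional to $v_s$.

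For an operator, put $v(\sum c_\alpha\vartheta^\alpha)=\min v(c_\alpha)$. The derivations $\vartheta_i$ do not decrease $v$, so $v(\delta)\le-v(f)$.

\emph{Step 2: the reduced norm.}
Spread all these data out over a finitely generated $\mathbb Z$-algebra. A subscript $p$ denotes a geometric fiber over a sufficiently general closed point, of characteristic $p$. The formula for $v_s$ remains valid there, because it amounts to the algebraic independence of finitely many functions on $S$.

By \cite[\S2.2]{BMR}, the crystalline differential operators on $X_p^\circ$ form an Azumaya algebra of degree $p^d$ over their center. The center is identified with the functions on $U_p$ by the Frobenius-semilinear map $\iota$ with $\iota(c)=c^p$ and $\iota(\eta_i)=\vartheta_i^p-\vartheta_i$. Let $g_p\in\cO(U_p)$ be such that $\iota(g_p)$ is the reduced norm of $\delta$.

The generic fiber of this algebra is a division ring. Both $v$ and minus the order extend to valuations of it, since their associated graded rings are domains. By Wedderburn's factorization theorem, the reduced norm of $\delta$ is a product of $p^d$ conjugates of $\delta$. Moreover $v(\iota g)=p\,v_0(g)$, and $\iota g$ has order $p\deg_\eta g$. Therefore
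\begin{equation}\label{norm}
\deg_\eta g_p=Np^{d-1},\qquad v_0(g_p)=p^{d-1}v(\delta).
\end{equation}
In particular $v_s(g_p)\le p^{d-1}(sN-v(f))$. Thus $\ord_Sg_p\le-\kappa p^{d-1}$, with $\kappa>0$ independent of the fiber.

Formula \eqref{norm} also holds, in suitable coordinates, for the restriction to $\C(X)$ of any other boundary component of $W$, including when that restriction is trivial. So all poles of $g_p$ have order $O(p^{d-1})$. Choose an effective $L$, with support the boundary and independent of the fiber, such that $g_p\in H^0(W_p,p^{d-1}L)$. We may assume that $H^0(W,L)$ contains functions $b_1,\dots,b_n$ that are algebraically independent in all our fibers.

\emph{Step 3: volumes.}
Let $L'$ be $L$ with the component $S$ removed. Since $\ord_S\ge0$ on $A$, we have $H^0(W,kL)=H^0(W,kL')$ for all $k$.

Intersecting with an ample class shows that a nonzero element of $H^0(W_p,kL)$ vanishes along $S$ to order at most $Ck$, with $C$ independent of the fiber. Fix $0<\gamma<\min(1,\kappa/C)$, and let $k=jp^{d-1}$. If $Q\ne0$ is a polynomial of degree at most $\gamma k$, then $g_p^jQ(b_1,\dots,b_n)$ lies in $H^0(W_p,2kL)$ and has a pole along $S$. Together with semicontinuity, this gives
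$$h^0(W_p,2kL)-\binom{\lfloor\gamma k\rfloor+n}{n}\ge h^0(W_p,2kL')\ge h^0(W,2kL).$$
Hence $\vol(L_p)\ge\vol(L)+(\gamma/2)^n$.

On the other hand, for fixed $m$ the divisor $mP_m$ is free on sufficiently general fibers. Fujita approximation in characteristic $p$ \cite{Takagi} and the Khovanskii--Teissier inequality then give
$$\vol(L_p)\le\frac{(L\cdot P_m^{n-1})^n}{(P_m^n)^{n-1}}.$$
By \eqref{ortho} the right side tends to $\vol(L)$, a contradiction.
\end{proof}

\section{An upper bound from Bochner's formula}\label{upper}

Call a real number $c\ge0$ \emph{admissible} if there is a model $B$ such that $a(w)+c\,w(\fa)>0$ for every divisorial valuation $w$ that is nonnegative on $B$. It is enough to check this on the components of the complement of $U$ in one log resolution of $(\Spec B,\fa)$. In particular, all large $c$ are admissible. The next result does not use $D$-simplicity.

\begin{prop}\label{upperbound}
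If $c$ is admissible, then $\lambda(w)\le a(w)+c\,w(\fa)$ for all $w\in\Sigma$.
\end{prop}

The idea is that $\pi$ is nearly bounded for a K\"ahler metric with volume form $|\fa|^{2c}|\Omega|^2$, because the Ricci curvature of such a metric is bounded above. We regularize as in \cite{Guenancia}, and we use an auxiliary Monge--Amp\`ere equation in the manner of \cite{GPT}.

Let $B$ be a model for $c$, with generators $b_i$ that include the $f_i$. Choose a compactification $W$ on which the maps $[1:b_1:b_2:\cdots]$ and $[f_1:\dots:f_l]$ are regular. After rescaling, we may assume that $w=\ord_{S_0}$ for a boundary component $S_0$. Choose $L$ so large that
\begin{itemize}
\item $b_i\in H^0(W,L)$ for all $i$;
\item $\lambda(S)\le\ord_SL$ and $\ord_S\fa\le\ord_SL$ for every boundary component $S$ of $W$.
\end{itemize}
For a boundary component $S$ of $W_m$, write $\ell_S=\ord_SL\ge1$. The inequality $\ord_S\fa\le\ell_S$ persists on $W_m$, because the $f_i$ generate an invertible fractional ideal on $W$.

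The following lemma is close to Trusiani's bound on discrepancies in Fujita approximations \cite{Trusiani}.

\begin{lem}\label{rees}
There is a constant $C_0$, independent of $m$, such that $\lambda(S)\le C_0\ell_S$ for every boundary component $S\subset W_m$ with $P_m^{n-1}\cdot S>0$.
\end{lem}

\begin{proof}
Write $\rho=\rho_m(S)$. The bracket of two elements of $H^0(mL)$ lies in $H^0((2m+1)L)$. By Lemma~\ref{uniform}, its order along $S$ is at least $-2m\rho-(3C+1)\ell_S$. It therefore suffices to span $\Omega^1(\log S)$ at the generic point of $S$ by forms $d\log g$, with $g\in H^0(mL)$ and $\ord_Sg\le-m\rho+\ell_S$.

The system $|mP_m|$ is generically finite on $S$. So there are $g_0,\dots,g_{n-1}\in H^0(mL)$ of order $-m\rho$ such that the $g_i/g_0$, $i\geq1$, are algebraically independent on $S$. If $\rho>0$, these functions suffice. If $\rho=0$, then $S$ has a center on $\Spec B$ outside $U$, and we add an $f_i$ with $0<\ord_Sf_i\le\ell_S$.
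\end{proof}

\begin{proof}[Proof of Proposition~\ref{upperbound}]
Write $dd^c=i\partial\bar\partial$. Put $\psi=\log(1+\sum|b_i|^2)$ and
$$\mu=\Bigl(\sum|f_i|^2\Bigr)^ce^{-k\psi}|\Omega|^2 .$$
By admissibility, $\mu$ has finite mass for large $k$. Fix such a $k$, and scale $\mu$ to have mass one. On each $W_m$, let $s_S$ be the canonical section of $\cO(S)$, with a smooth metric such that $|s_S|\le1$. Then $\mu$ is $\prod|s_S|^{2(F_S-1)}$ times a smooth positive volume form, where all $F_S>0$. Moreover $F_{S_0}=a(w)+c\,w(\fa)$.

Let $\phi_0=-\log|s_{2L}|^2$, for a smooth metric on $\cO_W(2L)$. Let $\mathcal P$ be the set of plurisubharmonic functions $\phi$ on $U$ with $\sup(\phi-\phi_0)=0$. The functions $\phi-\phi_0$ form a compact family of quasi-plurisubharmonic functions on $W$. By the uniform Skoda estimate, there is $\alpha>0$ such that
\begin{equation}\label{skoda}
\sup_{\phi\in\mathcal P}\int_We^{-\alpha(\phi-\phi_0)}\,dV_W<\infty .
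\end{equation}
In particular, $\phi$ and $dd^c\phi$ have uniformly bounded mass on each compact subset of $U$.

\emph{Step 1: the metrics.}
Put $C_1=C_0+k+1$. For a $\mathbb Q$-divisor $P=\sum P_SS$ supported on the boundary of $W_m$, set
$$\gamma_S=\max\bigl(0,\ \lambda(S)+k\ell_S+1-C_1P_S\bigr).$$
For $P=P_m$, Lemma~\ref{rees} gives $\sum\gamma_S\,P^{n-1}\cdot S\le C_1(L-P_m)\cdot P_m^{n-1}$. By \eqref{ortho}, we can perturb $P_m$ to an ample divisor $P$, supported on the boundary, such that
\begin{equation}\label{small}
P\le P_m+\tfrac1mL,\qquad P^n\to\vol(L),\qquad \sum_S\gamma_S\,P^{n-1}\cdot S\to0 .
\end{equation}

For $\epsilon>0$, let $\tau_S=\log(1+\epsilon/|s_S|^2)$. Let $\mu_m$ be the probability measure proportional to $\exp\bigl(\sum(F_S-1)\tau_S\bigr)\mu$. It is a smooth positive volume form on $W_m$. By Yau's theorem \cite{Yau}, there is a K\"ahler form $\omega_m\in2\pi c_1(P)$ with $\omega_m^n$ proportional to $\mu_m$. Since $P\le 2L$, we have $\omega_m=dd^c\phi_m$ on $U$ for some $\phi_m\in\mathcal P$ with $\phi_m+\sum P_S\log|s_S|^2$ smooth. On $U$,
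$$\Ric\omega_m\le k\,dd^c\psi+\sum(1-F_S)\,dd^c\tau_S .$$

Convexity of $\log(1+e^x)$ gives $dd^c\tau_S\ge-\frac{\epsilon}{\epsilon+|s_S|^2}\,dd^c\log|s_S|^2$ on $U$. Put
$$\Psi_m=k\psi+\sum_{F_S<1}(1-F_S)\tau_S\ \ge0,\qquad \beta_m=\sum_S\frac{\epsilon}{\epsilon+|s_S|^2}\,\varpi,$$
where $\varpi$ is a large K\"ahler form on $W_m$, independent of $\epsilon$. Then $dd^c\Psi_m+\beta_m$ is semipositive and at least $\Ric\omega_m$. Let $\Delta=\tr_{\omega_m}dd^c$. Bochner's formula bounds $-\Delta\log|\pi|^2_{\omega_m}$ above by the sum of the two largest Ricci eigenvalues, and hence by the trace of $dd^c\Psi_m+\beta_m$. So the function
$$h_m=\log|\pi|^2_{\omega_m}+\Psi_m-C_1\phi_m$$
satisfies, on $U$,
\begin{equation}\label{bochner}
\Delta h_m\ge-nC_1-\tr_{\omega_m}\beta_m,\qquad h_m\le-\sum\gamma_S\log|s_S|^2+O(1).
\end{equation}
The $O(1)$ term may depend on $m$ and $\epsilon$.

Keep $m$ and $P$ fixed and let $\epsilon\to0$. The densities of $\mu_m$ are bounded in $L^q$ for some $q>1$, so the potentials of $\omega_m$ are uniformly bounded on $W_m$ \cite{Kolodziej}. By the Chern--Levine--Nirenberg inequality, the integrals of $-\log|s_S|$ against $\varpi\wedge\omega_m^{n-1}$ stay bounded. Hence $\int\beta_m\wedge\omega_m^{n-1}\to0$. We may therefore choose $\epsilon=\epsilon(m)$ so that, as $m\to\infty$:
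\begin{itemize}
\item $\int\beta_m\wedge\omega_m^{n-1}\to0$;
\item $\mu_m/\mu\to1$ and $\Psi_m\to k\psi$, locally uniformly on $U$.
\end{itemize}
In particular $\mu_m\to\mu$ in total variation.

\emph{Step 2: an upper bound for $h_m$.}
Fix $0<\eta<1$. Choose $0<\theta<1/2$ with $\eta(2\theta)^{-1/n}\ge C_1+\eta$. On a compact subset of $U$, $|\pi|_{\omega_m}$ is at most a constant times the trace of $\omega_m$ with respect to a fixed metric. By the mass bounds and Chebyshev's inequality, there is a number $t$ such that
$$O_m=\{h_m+\eta(\phi_0-\phi_m)\ge t\}$$
has $\mu_m(O_m)\le\theta$ for all large $m$.

Choose a smooth $G_m>0$ on $W_m$ with $\int G_m\,d\mu_m=1$ and $G_m\ge1/(2\theta)$ on $O_m$. By Yau's theorem, there is $\phi_m'\in\mathcal P$, with $\phi_m'-\phi_m$ smooth on $W_m$, such that $(dd^c\phi_m')^n=G_m\omega_m^n$. The inequality of arithmetic and geometric means gives $\Delta\phi'_m\ge n(2\theta)^{-1/n}$ on $O_m$. Put
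$$u_m=\max\bigl(0,\ h_m+\eta(\phi_m'-\phi_m)-t\bigr).$$
This function vanishes outside $O_m$, because $\phi_m'\le\phi_0$. Hence $\Delta u_m\ge-\tr_{\omega_m}\beta_m$ on $U$.

We claim that $u_m\to0$ in measure. By \eqref{bochner}, the function $u_m+\sum\gamma_S\log|s_S|^2$ is bounded above. The lower bound for its Laplacian therefore extends across the boundary, which is a polar set. By the Poincar\'e--Lelong formula,
$$dd^cu_m\wedge\omega_m^{n-1}\ge-\Bigl(\beta_m+2\pi\sum\gamma_S[S]\Bigr)\wedge\omega_m^{n-1}\quad\text{on }W_m.$$
The left side has integral zero. The mass of the right side tends to zero, by \eqref{small} and the choice of $\epsilon$. So the total variation of the left side tends to zero.

Let $\bar u_m=\min(u_m,1)$. For smooth $u\ge0$, integration by parts gives $\int|\partial\min(u,1)|^2\le\int|\Delta u|$. Applying this to heat-kernel regularizations of $u_m$, we get $\int|\partial\bar u_m|^2_{\omega_m}d\mu_m\to0$. The Cauchy--Schwarz inequality and the mass bound for $\omega_m$ now give $d\bar u_m\to0$ in $L^1_{\mathrm{loc}}(U)$, for a fixed metric. Since $U$ is connected, every $L^1_{\mathrm{loc}}$ limit of the $\bar u_m$ is constant. The constant is zero because $\mu_m(O_m)<1/2$. This proves the claim.

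\emph{Step 3: evaluation near $S_0$.}
Take a coordinate polydisc $\{|z_i|\le4\}\subset W$ at a general point of $S_0$. We may assume that it meets the boundary exactly in $\{z_1=0\}$, and that $z_1^{\lambda(w)}\pi$ is a nowhere vanishing logarithmic bivector on it. For small $r$, let
$$K_r=\{r\le|z_1|\le2r,\ \ |z_i|\le1\text{ for }i\ge2\}.$$
We compute traces, determinants and Euclidean norms on $K_r$ in the coordinates $(z_1/r,z_2,\dots,z_n)$. Below, $C$ denotes constants independent of $r$, $\eta$ and $m$, and $m$ is large in terms of $r$ and $\eta$.

Since $w\in\Sigma$, the coefficient of $S_0$ in $P_m$ is zero. By \eqref{small}, the function $\phi_m+\frac1m\ell_{S_0}\log|z_1|^2$ extends plurisubharmonically over the general points of $S_0$, and hence over the whole polydisc. The maximum principle bounds it by its values on the torus $\{|z_i|=3\}$, where $\phi_m\le\phi_0$. Thus $\phi_m\le C$ on $K_r$.

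By \eqref{skoda} and Jensen's inequality, the mean of $|\phi|$ over a fixed enlargement of $K_r$ is at most $C\log(1/r)$ for all $\phi\in\mathcal P$. The same bound then holds for the mean of $\tr dd^c\phi$ over $K_r$. Together with Step~2, this gives a point of $K_r$ at which
$$\tr\omega_m\le C\log(1/r),\qquad -\phi_m'\le C\log(1/r),\qquad u_m\le1.$$
At this point $|\pi|^2_{\omega_m}\le C_\eta\,r^{-C\eta}$, with $C_\eta$ independent of $r$.

At the same point $\det\omega_m\ge r^{2F_{S_0}}/C$, and the Euclidean norm of $\pi$ is at least $r^{-\lambda(w)}/C$. The product of any two eigenvalues of $\omega_m$ is at least $\det\omega_m/(\tr\omega_m)^{n-2}$. Therefore
$$\frac{r^{2F_{S_0}-2\lambda(w)}}{C\log(1/r)^{n-2}}\le C_\eta\,r^{-C\eta}.$$
Letting $r\to0$ and then $\eta\to0$, we obtain $\lambda(w)\le F_{S_0}$.
\end{proof}

\section{$D$-simplicity and symplectic singularities}\label{symplectic}

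A normal variety is \emph{symplectic} if its smooth locus has a symplectic form that extends regularly to a resolution. It is equivalent to require a symplectic form on the smooth locus together with Gorenstein rational singularities \cite{Nam01}.

\begin{thm}\label{symp}
Suppose that $\delta(f)=1$ for some $f\in\fa$ and $\delta\in D_R$, as is the case when $R$ is $D$-simple. Then $A$ is finitely generated and $\Spec A$ is symplectic.
\end{thm}

\begin{proof}
Let $N$ be the order of $\delta$, and let $c$ be admissible. Propositions~\ref{lowerbound} and~\ref{upperbound} give
\begin{equation}\label{gain}
a(w)+(c-1/N)\,w(\fa)\ge0\qquad(w\in\Sigma).
\end{equation}
We claim that every $c'\ge0$ with $c'>c-1/N$ is admissible.

Fix a model $B$, and a projective $\C^*$-equivariant log resolution $W\to\Spec B$ that is an isomorphism over $U$. Write $\fa\cO_W=\cO(-L)$. Choose algebraically independent $x_1,\dots,x_d\in R$. An element of $A_j$ is a form of degree $j$ in the symbols of the $\partial/\partial x_i$, with coefficients in $R$. Hence $A_j\subset H^0(W,C'jL)$ for a fixed integer $C'$.

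Let $B_m$ be the model generated by $B$ and $H^0(W,mL)$. Let $w$ be given by a component of the complement of $U$ in an equivariant log resolution of $(\Spec B_m,\fa)$. Then $\rho_m(w)=0$. By Lemma~\ref{uniform}, $w\ge-js$ on $A_j$, where $s=CC'w(\fa)/m$.

Since $w$ is $\C^*$-invariant, the formula
$$w'\Bigl(\sum g_j\Bigr)=\min_j\bigl(w(g_j)+js\bigr),\qquad g_j\in A_j,$$
defines a valuation $w'\in\Sigma$ with $w'(\fa)=w(\fa)$. Both valuations are monomial extensions of the same valuation of the field of $\C^*$-invariants. As $\Omega$ has weight $d$, we get $a(w')=a(w)+ds$. Now \eqref{gain} gives
$$a(w)+c'w(\fa)\ge\bigl(c'-c+1/N-dCC'/m\bigr)\,w(\fa),$$
which is positive for large $m$. This proves the claim.

After finitely many applications of the claim, $0$ is admissible. Take $B$ to be a corresponding model, and $W$ as above. Then $K_W=\operatorname{div}\Omega$ is effective and supported on the reduced divisor $E=W\smallsetminus U$. The pair $(W,\frac12E)$ is klt, so $\bigoplus_kH^0(W,k(2K_W+E))$ is finitely generated by \cite[Theorem~1.2]{BCHM}. This ring surjects onto $A$, because $2K_W+E$ is effective with support $E$. Hence $A$ is finitely generated.

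The variety $Y=\Spec A$ is normal. Since $\cO(U)=A$, the complement of $U$ in $Y$ has codimension at least two. So $\sigma$ extends to a symplectic form on the smooth locus of $Y$, and $\Omega$ trivializes $K_Y$. Finally, $a(w)>0$ for all divisorial valuations with a center on $Y$. Thus $Y$ is canonical and Gorenstein.
\end{proof}

\section{The Fourier transform}\label{fourier}

We quote the following package of results.

\begin{thm}[Xu--Zhuang, Odaka]\label{hk}
Let a torus $T_1$ act effectively on a symplectic variety, fixing a point and scaling the form by a character. The formal neighborhood of that point is isomorphic, compatibly with $T_1$ and the forms, to that of the vertex $o$ of a K-polystable symplectic cone $(Y,\sigma)$. Here a torus $T\supset T_1$ acts effectively on $Y$ and scales $\sigma$. The Reeb vector $\xi$ is a real cocharacter of $T$ with positive weights on the ideal of $o$, normalized so that $\sigma$ has weight $2$.

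Moreover, $M=Y_{\mathrm{reg}}\smallsetminus\{o\}$ has a K\"ahler cone metric with radius $r$ such that:
\begin{enumerate}
\item[(a)] $r$ is invariant under the compact torus of $T$, and $r\partial_r$ generates $\exp(t\xi)$;
\item[(b)] $r$ is comparable to a continuous proper function on $Y$ that vanishes only at $o$;
\item[(c)] $\sigma$ is parallel;
\item[(d)] on each annulus $\{r_1\le r\le r_2\}$ there are smooth functions $0\le\chi_k\le1$, vanishing near the singular locus, with $\chi_k\to1$ pointwise and $\int|d\chi_k|^2\to0$.
\end{enumerate}
\end{thm}

The formal isomorphism with a K-semistable cone is \cite[Theorem~6.2]{XZ}. It can be made equivariant because the maximal tori of the group of formal automorphisms scaling $\sigma$ are conjugate \cite[\S6]{XZ}. Polystability is \cite[Theorem~1.2]{Odaka}, and (c) is \cite[Theorem~1.1]{Odaka}. For (a), (b) and (d), see \cite[\S\S1--2]{Odaka}.

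\begin{proof}[Proof of Theorems~\ref{main} and~\ref{local}]
In Theorem~\ref{local}, shrink $X$ so that Theorem~\ref{symp} applies. Apply Theorem~\ref{hk} to $\Spec A$ at the point $x$ of the zero section, with $T_1$ the torus of the grading by order. Let $R_1\subset\cO(Y)$ be the ring of $T_1$-invariants. It is normal, and $\widehat R_1\cong\widehat\cO_{X,x}$. The map $\Lambda\colon\cO(Y)\to A(R_1)$ of Remark~\ref{lambda} is an isomorphism, because in each order it becomes one after completion.

In Theorem~\ref{main}, take $x$ to be the vertex and enlarge $T_1$ by the given grading. Then $T_1$ contains a cocharacter with positive weights. Passing to finite vectors for it, we get $A\cong\cO(Y)$.

In both cases we may thus assume that $Y=\Spec A(R)$ is the cone of Theorem~\ref{hk}. Let $\mm$ be the cocharacter giving the order, and put
$$\mm'=\xi-\mm,\qquad \ee=\mm'-\mm .$$
The form $\sigma$ has weight $1$ for $\mm$ and for $\mm'$, and weight $0$ for $\ee$. The fixed locus of $\mm$ is $X$, and $X\cap M=X^\circ$. Let $q\colon Y\to X$ be the projection. We will show that the roles of $\mm$ and $\mm'$ can be exchanged. The required grading will be $\ee$.

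\emph{Step 1: a rotating flow.}
Let $I$ be the complex structure, and write $\operatorname{Re}\sigma=\langle Q\,\cdot,\cdot\rangle$. Then $J=Q(-Q^2)^{-1/2}$ and $K=IJ$ complete $I$ to a parallel quaternionic structure. For a real cocharacter $\eta$, let $\vv_\eta$ be the vector field generating $\exp(t\eta)$. Put $\rr=\vv_\xi=r\partial_r$.

On a cone $\nabla\rr=\mathrm{id}$. So $I\rr$, $J\rr$ and $K\rr$ are Killing fields that preserve $r$ and commute with $\rr$. Their covariant derivatives are $I$, $J$ and $K$, and
$$[J\rr,I\rr]=2K\rr,\qquad [J\rr,K\rr]=-2I\rr.$$
The Killing field $Z=I\vv_\ee$ preserves $I$, $\sigma$ and $\rr$, so it commutes with all three. Let $\Theta_t$ be the local flow of $J\rr$, which we do not assume to be complete. Where it is defined,
\begin{equation}\label{rotate}
(\Theta_t)_*I=\cos(2t)\,I-\sin(2t)\,K,\qquad(\Theta_t)_*\rr=\rr,\qquad(\Theta_t)_*Z=Z.
\end{equation}

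Let $x\in X^\circ$. At $x$ we have $\vv_\mm=0$, so $Z=I\rr$. By \eqref{rotate}, at the point $\Theta_t(x)$ we have $Z=\cos(2t)I\rr-\sin(2t)K\rr$. For $0<t<\pi/2$ this reads
$$J\rr=\cot(t)\,\vv_\mm-\tan(t)\,\vv_{\mm'} .$$
Integrating, we find a point $s(x)\in M$ such that
\begin{equation}\label{orbit}
\Theta_t(x)=(\sin t)^{\mm}(\cos t)^{\mm'}\cdot s(x).
\end{equation}
The right side stays in $M$, so the flow from $x$ exists for $0\le t<\pi/2$. Letting $t\to0$ shows that $q(s(x))=x$.

Up to a dilation, $s$ is the restriction of $\Theta_{\pi/4}$ to $X^\circ$. The isometric involution $(-1)^\mm$ has fixed locus $X^\circ$ near $x$ and anticommutes with $J$ and $K$. Hence $KT_xX$ is orthogonal to $T_xX$. By \eqref{rotate}, $s(X^\circ)$ is a totally real submanifold of $M$ of half the real dimension. In particular, every nonempty open piece of it is Zariski dense in $Y$.

Let $g\in A$ be a nonzero weight vector, with weights $m,m'$ for $\mm,\mm'$. By \eqref{orbit},
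$$g(\Theta_tx)=(\sin t)^m(\cos t)^{m'}g(s(x)).$$
The left side is bounded as $t\to\pi/2$, by (b). Since $g\circ s\not\equiv0$, we conclude that $m'\ge0$.

Let $R'\subset A$ be the part of $\mm'$-weight zero. Then $X'=\Spec R'$ is normal, it is the fixed locus of $\mm'$, and there is a retraction $q'\colon Y\to X'$. We have
\begin{equation}\label{limit}
\lim_{t\to\pi/2}\Theta_t(x)=q'(s(x)).
\end{equation}

\emph{Step 2: $\dim X'\ge d$.}
Let $H_\eta=\langle\vv_\eta,\rr\rangle=\frac12\vv_\eta(r^2)$. For $\alpha,\beta>0$, put
$$\mathcal V(\alpha,\beta)=\int_Me^{-\alpha H_\mm-\beta H_{\mm'}}\,dV .$$
By (c), $dV$ is a constant multiple of $|\Omega|^2$, so annuli have finite volume.

We first show that $\mathcal V$ is symmetric. The functions $\nu_1=\langle Z,I\rr\rangle=H_\ee$ and $\nu_2=\langle Z,K\rr\rangle$ satisfy $(J\rr)\nu_1=2\nu_2$ and $(J\rr)\nu_2=-2\nu_1$. The field $J\rr$ is divergence free and has length $r$. Integrating by parts with the cutoffs of (d), we get
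$$\int_M(J\rr)\bigl(G(r,\nu_1,\nu_2)\bigr)\,dV=0\qquad\text{for all }G\in C_c^\infty(\mathbb R_{>0}\times\mathbb R^2).$$
So the image of $dV$ under $(r,\nu_1,\nu_2)$ is invariant under rotations of $\mathbb R^2$. Since $2H_\mm=r^2-\nu_1$ and $2H_{\mm'}=r^2+\nu_1$, we have $\mathcal V(\alpha,\beta)=\mathcal V(\beta,\alpha)$.

The function $H_\mm$ vanishes on $X^\circ$ and is invariant under $(-1)^\mm$, so it vanishes there to second order. As $X^\circ$ has real codimension $2d$, we get $\mathcal V(1/\epsilon,1)\ge c\,\epsilon^d$ for small $\epsilon$, with $c>0$. By dilation,
\begin{equation}\label{Vlower}
\mathcal V(\epsilon,1)=\mathcal V(1,\epsilon)=\epsilon^{-2d}\,\mathcal V(1/\epsilon,1)\ge c\,\epsilon^{-d}.
\end{equation}

Next we bound $\mathcal V$ above. Consider the Hilbert space of holomorphic functions on $M$ that are square integrable for $e^{-kr^2}dV$. It has an orthonormal basis $g_j$ of eigenfunctions for the compact torus. These extend to $Y$ by normality, so they are weight vectors in $A$.

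The manifold $M$ admits a complete K\"ahler metric, and $r^2$ is a potential for a multiple of the cone metric. The construction of peak sections \cite{Tian}, by the $L^2$ estimates for $(n,0)$-forms \cite{Demailly}, therefore gives a constant $c_n>0$ such that
$$\sum_j|g_j|^2\ge c_nk^ne^{kr^2}$$
on any given compact subset of $M$, once $k$ is large. Put $\eta=\epsilon\mm+\mm'$. Evaluate this inequality at $\exp(-\eta/2k)\,y$, multiply by $e^{-kr(y)^2}$, and integrate over $y$. Fatou's lemma gives
\begin{equation}\label{Vupper}
c_n\mathcal V(\epsilon,1)\le\liminf_{k\to\infty}\ k^{-n}\sum_\chi\dim(A_\chi)\,e^{-\langle\chi,\eta\rangle/k},
\end{equation}
where $\chi$ runs over the characters of $T$.

Choose weight vectors $y_i$ of positive $\xi$-weight generating $A$. The standard monomials for a term order form a basis of $A$. This basis is a finite disjoint union of sets, each consisting of a fixed monomial times all monomials in some algebraically independent subset of the $y_i$. Such a subset has at most $n$ elements, and at most $\dim X'$ of them have $\mm'$-weight zero. Summing geometric series, we see that the right side of \eqref{Vupper} is $O(\epsilon^{-\dim X'})$. Comparison with \eqref{Vlower} gives $\dim X'\ge d$.

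\emph{Step 3: $X'$ is conjugate to $X$.}
The variety $Y$ is a finite union of locally closed symplectic leaves \cite{Kaledin}. Consider the leaf containing the generic point of $X'$. Its form has $\mm'$-weight $1$, so $X'$ is isotropic in it. By Step~2, this leaf is $Y_{\mathrm{reg}}$ and $\dim X'=d$.

At a point of $X'\cap M$, the weight space of $\mm'$ of weight $0$ in the tangent space has dimension $d$. The form $\sigma$ pairs it with the space of weight $1$. So there are no other weights, and $\exp(2\pi i\mm')\in T$ acts trivially on the tangent space, hence on $Y$. Thus $\mm'$, $\xi$ and $\ee$ are integral. On $R$ we have $\ee=\xi$, which is a positive grading. Since $\ee$ preserves the bracket, it induces on $A$ the grading by degree.

By Zariski density, $q'(s(x))\in M$ for $x$ in a dense open subset of $X^\circ$. For such $x$, \eqref{limit} shows that the flow extends to time $\pi/2$, and $q'\circ s=\Theta_{\pi/2}$ near $x$ on $X^\circ$. By \eqref{rotate}, this map is antiholomorphic. So for $g\in R'$ the smooth function
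$$\cF_0(g)=\overline{g\circ s}=\overline{g\circ q'\circ s}$$
is holomorphic on a dense open subset of $X^\circ$, and hence on all of it. It is locally bounded on $X$ by (b), so it extends to $X$ by normality. If $g$ has $\xi$-weight $k$, then so does $\cF_0(g)$, which therefore lies in $R$.

We have obtained a conjugate-linear ring homomorphism $\cF_0\colon R'\to R$ preserving $\xi$-weights. It is injective because $s(X^\circ)$ is Zariski dense. Now that $X'$ meets $M$, Step~1 and the preceding paragraph apply with $\mm$ and $\mm'$ exchanged, and with $X'\cap M$ in place of $X^\circ$. They give a similar injection $R\to R'$. The weight spaces are finite-dimensional, so $\cF_0$ is bijective.

\emph{Step 4: proof of (1).}
Apply Remark~\ref{lambda} to $A$ with the grading $\mm'$, to get $\Lambda'\colon A\to A(R')$. Its kernel is a Poisson ideal whose zero set contains $X'$, and so meets $Y_{\mathrm{reg}}$. Hence the kernel is zero.

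Let $\cF$ be the composite of $\Lambda'$ with the conjugate-linear isomorphism $A(R')\to A(R)$ induced by $\cF_0$. An element of $A_{m,e}$ has $\mm'$-weight $m+e$. Also $\cF_0$ reverses $\ee$, since $\ee=-\xi$ on $R'$. Therefore $\cF(A_{m,e})\subset A_{m+e,-e}$. The injection $\cF$ preserves the finite-dimensional weight spaces of $\xi=2\mm+\ee$, so it is bijective.

\emph{Step 5: proof of (2).}
The isomorphism $\cF_0$ identifies $X'$ with the conjugate variety $\overline X$. Consider the morphism
$$(q,q')\colon U\to X\times\overline X .$$
By the definition of $\cF_0$, it sends $s(x)$ to $(x,x)$. The tangent space of the diagonal spans that of $X^\circ\times\overline{X^\circ}$ over $\C$. So $(q,q')$ is \'etale at $s(x)$, for every $x\in X^\circ$.

It follows that $q'\colon T^*_xX\to\overline X$ is \'etale at $s(x)$ and sends it to $x$. Under this map a function of degree $m$ pulls back to the restriction of an element of $A_{m,-m}$, which is a form of degree $m$ on $T_x^*X$. Conjugating gives the required map $\A^d\to X$. It is dominant, so $X$ is unirational, and so is $\Proj R$ for any positive grading.
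\end{proof}

\section{The differential signature}\label{signature}

For a local ring $(R,\fm)$ of dimension $d$, let $\fm^{\langle m+1\rangle}=\{f: D^mf\subset\fm\}$, and put $N_m=\dim_\C R/\fm^{\langle m+1\rangle}$. The differential signature is
$$s(R)=\limsup_{m\to\infty} \frac{d!\,N_m}{m^d}.$$
It depends only on $\widehat R$, and $s(R)>0$ implies that $R$ is $D$-simple \cite{BJNB}.

We use two boundedness theorems.
\begin{itemize}
\item The K-semistable Fano cones of a fixed dimension with normalized volume bounded below by a positive constant are fibers of finitely many flat $\mathbb Q$-Gorenstein families. Each family has a fiberwise good torus action containing the Reeb vectors \cite[Theorem~1.1]{XZbdd}.
\item There are only finitely many positively graded symplectic varieties of a given dimension, with homogeneous form, whose generators have bounded degree \cite{Nam16}.
\end{itemize}

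\begin{proof}[Proof of Theorem~\ref{finite}]
By Section~\ref{fourier}, we may assume that $R$ is graded by $\ee$ and that $(\Spec A,\xi)$ is K-polystable. Taking symbols and using (1), we see that an operator of order at most $m$ lowers degrees by at most $m$. Hence $\dim R_{\le m}\ge N_m$.

Choose homogeneous $\delta_1,\dots,\delta_{N_m}\in D^m$ such that the functionals $f\mapsto(\delta_if)(o)$ are linearly independent. These operators have degree at most $0$. They are linearly independent over $R$, because some matrix $(\delta_if_j)$ is invertible at $o$. Their multiples by $R_{\le m}$ therefore span a space of dimension at least $N_m^2$. It consists of operators of order and degree at most $m$. Taking symbols and using $\xi=2\mm+\ee$, we get
$$\dim A_{\xi\le3m}\ge N_m^2,\qquad\text{so}\qquad\vol(\xi)\ge\binom{2d}{d}9^{-d}\varepsilon^2.$$
The log discrepancy of $\xi$ is the weight of $\Omega$, which is $2d$. So the normalized volume is bounded below, and the cones lie in finitely many families.

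In each family, the multigraded Hilbert function and the weight of the canonical sheaf are locally constant. They determine the normalized volume function on the Reeb cone. The vector $\xi$ is the unique minimizer of that function with log discrepancy $2d$ \cite{LX}. So only finitely many vectors $\xi$ occur, and the rings $A$ are generated in bounded $\xi$-weight. As $\xi$ is integral, Namikawa's theorem leaves finitely many graded rings $(A,\xi)$.

Finally, $\mm$ is a cocharacter of the linear algebraic group of graded automorphisms of $A$. Its weights on a generator lie between $0$ and the $\xi$-weight of that generator, because $\mm,\mm'\ge0$. So $\mm$ lies in one of finitely many conjugacy classes, and $R$ is its ring of invariants.
\end{proof}

In particular, the differential signatures of normal singularities of a fixed dimension can accumulate only at $0$.

\section{Section rings and big tangent bundles}\label{sections}

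Theorem~\ref{main} strengthens the uniruledness obtained in \cite{Mallory}. It also gives a quantitative form of Hsiao's theorem.

\begin{cor}
Let $V$ be a complex projective manifold of positive dimension and $L$ an ample line bundle. Suppose that $R=\bigoplus_kH^0(V,L^k)$ is $D$-simple. Then $V$ is unirational. If moreover $V$ has no nontrivial $\C^*$-action, there is an integer $c\ge1$ such that
$$h^0(V,\Sym^{ck}T_V\otimes L^{-k})\ge h^0(V,L^k)\qquad\text{for all }k\ge0 .$$
\end{cor}

\begin{proof}
The first claim is part of Theorem~\ref{main}. Under the extra hypothesis, the second grading acts trivially on $V$, so it is $c$ times the first. Let $0\to\cO_V\to\mathcal E\to T_V\to0$ be the Atiyah extension of $L$. Then $A_{m,-ck}=H^0(V,\Sym^m\mathcal E\otimes L^{-k})$. By (1), this space has dimension $h^0(V,L^k)$ for $m=ck$, and it vanishes for $m=ck-1$. The claim follows from the exact sequence $0\to\Sym^{m-1}\mathcal E\to\Sym^m\mathcal E\to\Sym^mT_V\to0$.
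\end{proof}

\begin{rem}
Unirationality cannot be improved to rationality in Theorem~\ref{main}. Rings of invariants of finite linear groups are normal and $D$-simple, and some have nonrational fraction fields \cite{Saltman}. Normality cannot be dropped from Theorem~\ref{local}. Every unibranch curve singularity is $D$-simple \cite{SS}, and most are not completions of positively graded rings.
\end{rem}

\begin{quest}
Is a projective \emph{manifold} with a $D$-simple section ring rational? Is every normal, positively graded domain with property (1) of Theorem~\ref{main} $D$-simple?
\end{quest}

\begin{thebibliography}{BCHM}
\small
\bibitem[BCHM]{BCHM} C.~Birkar, P.~Cascini, C.~Hacon, J.~McKernan, Existence of minimal models for varieties of log general type, \emph{J. Amer. Math. Soc.} 23 (2010).
\bibitem[BDPP]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u aun, T.~Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, \emph{J. Algebraic Geom.} 22 (2013).
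\bibitem[BJN]{BJNB} H.~Brenner, J.~Jeffries, L.~N\'u\~nez-Betancourt, Quantifying singularities with differential operators, \emph{Adv. Math.} 358 (2019).
\bibitem[BMR]{BMR} R.~Bezrukavnikov, I.~Mirkovi\'c, D.~Rumynin, Localization of modules for a semisimple Lie algebra in prime characteristic, \emph{Ann. of Math.} 167 (2008).
\bibitem[Dem]{Demailly} J.-P.~Demailly, Estimations $L^2$ pour l'op\'erateur $\bar\partial$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, \emph{Ann. Sci. \'Ec. Norm. Sup.} 15 (1982).
\bibitem[FL]{FL} B.~Fu, J.~Liu, Symplectic singularities arising from algebras of symmetric tensors, \emph{J. Math. Pures Appl.} (2025).
\bibitem[GK]{GK} V.~Ginzburg, D.~Kazhdan, Differential operators on $G/U$ and the Gelfand--Graev action, \emph{Adv. Math.} 403 (2022).
\bibitem[GPT]{GPT} B.~Guo, D.~H.~Phong, F.~Tong, On $L^\infty$ estimates for complex Monge--Amp\`ere equations, \emph{Ann. of Math.} 198 (2023).
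\bibitem[Gue]{Guenancia} H.~Guenancia, Semistability of the tangent sheaf of singular varieties, \emph{Algebr. Geom.} 3 (2016).
\bibitem[HLS]{HLS} A.~H\"oring, J.~Liu, F.~Shao, Examples of Fano manifolds with non-pseudoeffective tangent bundle, \emph{J. Lond. Math. Soc.} 106 (2022).
\bibitem[Hsi]{Hsiao} J.-C.~Hsiao, A remark on bigness of the tangent bundle of a smooth projective variety and $D$-simplicity of its section rings, \emph{J. Algebra Appl.} 14 (2015).
\bibitem[Jia]{Jiao} J.~Jiao, The volume function is upper semicontinuous on families of divisors, arXiv:2504.16676.
\bibitem[Kal]{Kaledin} D.~Kaledin, Symplectic singularities from the Poisson point of view, \emph{J. Reine Angew. Math.} 600 (2006).
\bibitem[KM]{KM} T.~Kobayashi, G.~Mano, The Schr\"odinger model for the minimal representation of the indefinite orthogonal group $O(p,q)$, \emph{Mem. Amer. Math. Soc.} 213 (2011).
\bibitem[Ko{\l}]{Kolodziej} S.~Ko{\l}odziej, The complex Monge--Amp\`ere equation, \emph{Acta Math.} 180 (1998).
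\bibitem[Laz]{Laz} R.~Lazarsfeld, \emph{Positivity in Algebraic Geometry II}, Springer, 2004.
\bibitem[LS]{LS} T.~Levasseur, J.~T.~Stafford, Rings of differential operators on classical rings of invariants, \emph{Mem. Amer. Math. Soc.} 81 (1989).
\bibitem[LX]{LX} C.~Li, C.~Xu, Stability of valuations: higher rational rank, \emph{Peking Math. J.} 1 (2018).
\bibitem[Mal]{Mallory} D.~Mallory, Bigness of the tangent bundle of del Pezzo surfaces and $D$-simplicity, \emph{Algebra Number Theory} 15 (2021).
\bibitem[Na1]{Nam01} Y.~Namikawa, Extension of 2-forms and symplectic varieties, \emph{J. Reine Angew. Math.} 539 (2001).
\bibitem[Na2]{Nam16} Y.~Namikawa, A finiteness theorem on symplectic singularities, \emph{Compos. Math.} 152 (2016).
\bibitem[NO]{NO} Y.~Namikawa, Y.~Odaka, Canonical torus action on symplectic singularities, preprint, 2025.
\bibitem[Oda]{Odaka} Y.~Odaka, Symplectic singularity as hyperK\"ahler cone, arXiv:2610.35510.
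\bibitem[Sal]{Saltman} D.~Saltman, Noether's problem over an algebraically closed field, \emph{Invent. Math.} 77 (1984).
\bibitem[Smi]{Smith} K.~E.~Smith, The $D$-module structure of $F$-split rings, \emph{Math. Res. Lett.} 2 (1995).
\bibitem[SS]{SS} S.~P.~Smith, J.~T.~Stafford, Differential operators on an affine curve, \emph{Proc. London Math. Soc.} 56 (1988).
\bibitem[Tak]{Takagi} S.~Takagi, Fujita's approximation theorem in positive characteristics, \emph{J. Math. Kyoto Univ.} 47 (2007).
\bibitem[Tia]{Tian} G.~Tian, On a set of polarized K\"ahler metrics on algebraic manifolds, \emph{J. Differential Geom.} 32 (1990).
\bibitem[Tru]{Trusiani} A.~Trusiani, A solution to the Yau--Tian--Donaldson conjecture through special Fujita approximations, arXiv:2605.30063.
\bibitem[XZ1]{XZbdd} C.~Xu, Z.~Zhuang, Boundedness of log Fano cone singularities and discreteness of local volumes, arXiv:2404.17134.
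\bibitem[XZ2]{XZ} C.~Xu, Z.~Zhuang, Stable degeneration, non-degenerate forms, and Kaledin's conjecture, with an appendix by H.~Guenancia, arXiv:2606.02401.
\bibitem[Yau]{Yau} S.-T.~Yau, On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation I, \emph{Comm. Pure Appl. Math.} 31 (1978).
\bibitem[Zhu]{Zhuang} Z.~Zhuang, Direct summands of klt singularities, \emph{Invent. Math.} 237 (2024).
\end{thebibliography}

\end{document}
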